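# Exact Variances and Determinants of Walk-Summable Gaussian Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that exact marginals of a sparse walk-summable Gaussian model cost no more, up to logarithmic factors, than those of a chain. For a model with $n$ nodes, $m$ nonzero integer parameters of polynomial size and an inverse-polynomial margin of walk-summability, a randomized algorithm finds all variances and edge covariances as exact fractions in $\tilde O(mn)$ bit operations. This holds at any tree-width, and on sparse graphs it matches the worst-case length of the output. We also compute the exact determinant of such a sparse model in $O(n^{2.067})$ bit operations, or in $\tilde O(n^{13/6})$ without fast matrix multiplication. Effective resistances and the number of spanning trees of a sparse graph can therefore be computed exactly faster than any known matrix multiplication algorithm.

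## 1 Introduction

Gaussian belief propagation (GaBP) is exact on trees. On a loopy walk-summable model it finds the correct means, but its variances omit some closed walks [2, 3]. Johnson, Chernyak and Chertkov [1] identified the orbits missing from its determinant estimate. They restored these orbits efficiently on grids and proposed extending their method to other sparse graphs. On general graphs, the known corrections pay for either structure or accuracy. Elimination and feedback message passing [4] need small tree-width or a small feedback vertex set. Sampling methods for Laplacians [5, 6, 7] take time polynomial in the inverse error.

We consider exact answers on arbitrary graphs. These are fractions with about $n$ digits, so we count bit operations. Solving one linear system per variance costs $\tilde O(mn^2)$, as does finding the determinant by Wiedemann's method [8] and Chinese remaindering. For sparse graphs, the best earlier bounds we know ignore sparsity and equal the cost $\tilde O(n^\omega)$ of matrix multiplication. They come from algorithms for the integer determinant [9], the Smith form [11] and the outer-product representation of the inverse [10, 12]. Any $\omega>9/4$ is now admissible [13, 14]. Recent faster algorithms for sparse matrices concern a single approximate linear system [15] or the Smith form modulo $p^2$ [16].

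Theorems 1 and 2 give the following bounds for walk-summable models with $m=\tilde O(n)$, with logarithmic factors omitted.

| Exact quantity | Earlier | Here | Here, with $\omega=3$ |
|---|---|---|---|
| Variances, edge covariances, edge effective resistances | $n^{2.251}$ | $n^2$ (optimal) | $n^2$ |
| Determinant, number of spanning trees | $n^{2.251}$ | $n^{2.067}$ | $n^{13/6}$ |
| Smith form, sandpile group | $n^{2.251}$ | $n^{2.101}$ | $n^{9/4}$ |

The main idea is to attach about $n/b$ weakly coupled random nodes to the model. This changes the covariance matrix by at most $2^{-2b}$, but it greatly simplifies the denominators. As a result, $b$ correct bits of an entry determine the perturbed entry exactly, which gives $2b$ correct bits of the original. Each doubling has the same cost. For the determinant we add a search that follows many unknown prime factors at once.

Several ingredients come from computer algebra. Exact solution by numerical refinement appears in [17]. Eberly, Giesbrecht and Villard [18] and Villard [19] used random low-rank perturbations and binary search to find invariant factors. Random rows of decreasing density go back to Wiedemann [8]. Lemma 6 adapts the methods of [10, 11] to sparse projections. What is new here is the doubling of precision through numerically negligible perturbations, and the simultaneous search of Section 4.

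## 2 Preliminaries

### 2.1 Models and Linear Solvers

Fix an integer $\gamma\ge1$ and let $n$ be large. Throughout, $J$ is a nonsingular $n\times n$ integer matrix with $m$ nonzero entries and spectral norms $\|J\|,\|J^{-1}\|\le n^\gamma$. We write $K=J^{-1}$. For a Gaussian model $p(x)\propto\exp(-\frac12x^TJx+h^Tx)$, this is the covariance matrix, and the mean is $Kh$.

*Notation.* Logarithms are binary, and $\tilde O$ hides powers of $\log n$. Put
$$H=\lceil\gamma n\log n\rceil,\qquad \lambda=\lceil\log^2n\rceil,$$
so that $|\det J|\le2^H$. An event holds *with high probability* if it fails with probability $2^{-\Omega(\lambda)}$. Our algorithms are Monte Carlo, and each relies on polynomially many such events.

We use nearly linear time integer arithmetic. In particular, continued fractions recover a fraction with denominator at most $2^b$ from an approximation within $2^{-2b-2}$, in nearly linear time [20]. We fix $\omega\in(2,3]$ such that $k\times k$ matrices of $b$-bit integers can be multiplied in $\tilde O(k^\omega b)$ bit operations.

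A *solver* for a matrix $W$ takes a vector $r$ of $O(\log n)$-bit integers. With probability at least $1/2$, it returns $x$ with $\|r-Wx\|\le\|r\|/8$. Failures can be detected and the call repeated. We let $T\ge m$ bound the bit cost of solvers for $J$ and $J^T$. The next two lemmas are standard.

**Lemma 1.** *Let $W$ be a real matrix of order $O(n)$ with $\tilde O(m)$ nonzero entries, whose binary expansions are available. Suppose $\|W\|,\|W^{-1}\|\le n^{O(1)}$ and $W$ has a solver of cost $\tilde O(T)$. For $\|r\|\le n^{O(1)}$ and $1\le\tau\le n^{O(1)}$, we can find $W^{-1}r$ within $2^{-\tau}$ in $\tilde O(T\tau)$ bit operations.*

*Proof.* We build a routine of level $j$ with relative residual at most $\delta_j=2^{-2^j-1}$. Level $0$ rescales and rounds $r$, then calls the solver. Level $j+1$ applies level $j$ to $r$, applies it again to the residual, and adds the two results. In exact arithmetic the relative residual would be at most $\delta_j^2$. Working with $O(2^j+\log n)$ bits relative to $\|r\|$ raises this to at most $2\delta_j^2=\delta_{j+1}$. The costs satisfy $C_{j+1}=2C_j+\tilde O(m2^j)$, so $C_j=\tilde O(T2^j)$. Take $2^j=O(\tau+\log n)$ large enough. ⋄

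Suppose $J$ is symmetric with positive diagonal part $\Delta$, and let $R=I-\Delta^{-1/2}J\Delta^{-1/2}$. We call $J$ *walk-summable with polynomial margin* if $\rho(|R|)\le1-n^{-\gamma}$. Here $\rho$ is the spectral radius and $|R|$ is taken entrywise.

*Example.* Take the Laplacian of a connected graph with positive integer weights of polynomial size, and delete one vertex's row and column. The smallest eigenvalue is at least $n^{-O(1)}$ and $R\ge0$. So this matrix is walk-summable with polynomial margin, for a suitable $\gamma$.

**Lemma 2.** *If $J$ is walk-summable with polynomial margin, we may take $T=\tilde O(m)$.*

*Proof.* Symmetric diagonally dominant (SDD) systems with $m$ nonzero entries of $O(\log n)$ bits and polynomial condition number can be solved to inverse-polynomial error in $\tilde O(m)$ bit operations [21, 22]. We reduce to this case by the scaling method of [23].

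Let $\bar J=\Delta^{1/2}(I-|R|)\Delta^{1/2}$. Then $J,\bar J\succeq n^{-\gamma}\Delta$. For $t\ge0$, the matrix $(\bar J+t\Delta)^{-1}$ is entrywise at least $((1+t)\Delta)^{-1}$.

Call $x$ a *scaling at $t$* if $\|(\bar J+t\Delta)x-\mathbf 1\|_\infty\le1/2$. For $t\le n^{O(1)}$, the entries of a scaling lie between $n^{-O(1)}$ and $n^{O(1)}$. With $X=\operatorname{diag}(x)$, both $X(\bar J+t\Delta)X$ and $X(J+t\Delta)X$ are SDD.

For a large enough $t=n^{O(1)}$, a rounding of $(t\Delta)^{-1}\mathbf 1$ is a scaling. A scaling at $t$ lets us solve systems in $\bar J+t\Delta$, which preconditions $\bar J+t\Delta/2$ within a factor of two. So $O(\log n)$ iterations give a scaling at $t/2$ with $O(\log n)$-bit entries. After $O(\log n)$ halvings we have $t\le n^{-\gamma}$. Then $J\preceq J+t\Delta\preceq2J$, and $J+t\Delta$ preconditions $J$. ⋄

### 2.2 Groups and Denominators

A finite abelian group $B$ is uniquely of the form $\bigoplus_i\mathbb Z/s_i$ with $s_{i+1}\mid s_i$. These *invariant factors* $s_i(B)$ are listed largest first and padded with ones. Thus $s_i(B)\le|B|^{1/i}$.

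For an integer matrix $Y$ with $r$ rows and full row rank, $\operatorname{coker}Y$ is $\mathbb Z^r$ modulo the columns of $Y$. Our main example is
$$A=\operatorname{coker}J,\qquad |A|=|\det J|.$$
Its invariant factors make up the *Smith form* of $J$.

For a prime $p$ and $j\ge1$, the *layer* $p^{j-1}B/p^jB$ is an $\mathbb F_p$-space of dimension $r(B)=\#\{i:p^j\mid s_i(B)\}$. Let $S\le B$ be generated by $k$ elements, and let $p^{j-1}S$ span $t$ dimensions of this layer. Then
$$t\le r(S)\le r(B),\qquad r(B)-k\le r(B/S)\le r(B)-t.\tag{1}$$
Indeed, $r(B)$ is the $p$-rank of $p^{j-1}B$, which contains $p^{j-1}S$. Also $p^{j-1}(B/S)$ is the quotient of $p^{j-1}B$ by $S\cap p^{j-1}B$, a group with at most $k$ generators that contains $p^{j-1}S$. In particular,
$$s_{i+k}(B)\mid s_i(B/S)\mid s_i(B).\tag{2}$$

For a matrix $\Gamma$ over $\mathbb Q/\mathbb Z$, let $s_i(\Gamma)$ be the invariant factors of the group generated by its columns. If $\sigma\Gamma=0$, there are matrices $P,Q$ invertible modulo $\sigma$ such that $P\Gamma Q$ is diagonal with entries $1/s_i(\Gamma)$. Hence the rows generate an isomorphic group. For $\Gamma$ of order $k$, such $P,Q$ can be found in $\tilde O(k^\omega\log2\sigma)$ bit operations [24, Ch. 7]. For a nonsingular integer matrix $M$, the map $u\mapsto M^{-1}u$ identifies $\operatorname{coker}M$ with the column group of $M^{-1}$ modulo $1$.

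### 2.3 Sparse Random Vectors

A *graded sequence* $\xi_1,\xi_2,\dots\in\{0,1\}^N$ has independent entries, and each entry of $\xi_i$ equals $1$ with probability $\pi_i=\min(1/2,\lambda/i)$. If $N=O(n)$, then with high probability the first $O(n)$ vectors have $\tilde O(n)$ nonzero entries in total.

If $\varphi:\mathbb Z^N\to\mathbb F_p^d$ is a surjective homomorphism, then for every $x$,
$$\Pr[\varphi(\xi_i)=x]\le(1-\pi_i)^d.\tag{3}$$
This is Odlyzko's argument [25]: choose $d$ unit vectors whose images form a basis, and condition on the other coordinates. Note that $(1-\pi_i)^i\le\max(2^{-i},e^{-\lambda})$.

**Lemma 3.** *Let $B$ be a quotient of $\mathbb Z^N$ with $\log|B|\le n^{O(1)}$. Let $S_k\le B$ be generated by the first $k$ vectors of a graded sequence. With high probability, for all $k$:*

*(a) $s_i(S_k)=s_i(B)$ for $i\le k-2\lambda$;*

*(b) $s_i(B/S_k)=s_{k+i}(B)$ for $i>\lambda$.*

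*Proof.* There are at most $\log|B|$ nonzero layers, so it suffices to treat one, of dimension $r$. Map $\mathbb Z^N$ onto it by $x\mapsto p^{j-1}x$. Expose $\xi_k,\dots,\xi_1$ in that order. Call a vector a *miss* if its image lies in the span of those already exposed and that span is proper.

First let $k=r-\lambda$. When $\xi_i$ is exposed, the span has codimension at least $i+\lambda$. By (3), with high probability there is no miss, so the images are independent.

Next let $k=r+\lambda$. For $i>2\lambda$ the codimension is at least $i-\lambda>i/2$, so $\xi_i$ misses with probability at most $e^{-\lambda/2}$. The remaining vectors have $\pi_i=1/2$, and at codimension $d$ each misses with probability at most $2^{-d}$. Their number of misses $F$ therefore satisfies
$$\mathbb E\,2^{F/2}\le\prod_{d\ge1}(1-2^{1/2-d})^{-1}=O(1).$$
With high probability there are at most $\lambda$ misses in all, so the images span the layer.

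For every $k$, the rank $t$ of the first $k$ images is thus at least $\min(k,r-\lambda)$, and it equals $r$ if $k\ge r+\lambda$. It follows that $t\ge\min(r,k-2\lambda)$, and (1) gives (a). By (1) we also have $r-k\le r(B/S_k)\le\max(r-k,\lambda)$. So for $i>\lambda$, we have $r(B/S_k)\ge i$ exactly when $r\ge k+i$. This is (b). ⋄

## 3 Exact Variances by Precision Doubling

Finding one column of $K$ exactly costs $\tilde O(Tn)$, by Lemma 1 and continued fractions. The same bound holds for entries spread over all columns.

**Theorem 1.** *Any $m'$ prescribed entries of $K$ can be computed as exact fractions, with high probability, in $\tilde O((T+m')n)$ bit operations.*

The proof uses a perturbation of $J$ and a way to extract the large denominators of an inverse.

### 3.1 Bordered Models

Draw a graded sequence $u_1,\dots,u_{2n}$ in $\mathbb Z^n$ once and for all. We assume that it has $\tilde O(n)$ nonzero entries and satisfies Lemma 3 for $A$. Write $A_k=A/\langle u_1,\dots,u_k\rangle$.

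Let $0\le k\le2n$ and $N=n+k$. Let $a=(a_1,\dots,a_k)$ be positive integers and $b\ge0$ an integer, with $kb+\sum_i\log a_i=\tilde O(n)$. Set
$$Y=[\,J\ \ a_1u_1\ \cdots\ a_ku_k\,],\qquad A(a)=\operatorname{coker}Y=A/\langle a_1u_1,\dots,a_ku_k\rangle.$$
Put $\nu=4n^{\gamma+1}$, $\Theta=48n\nu^2$ and $D_i=2^b\Theta a_i$. The *bordered matrix* $M=M(a,b)$ is obtained by appending to $Y$ the rows
$$y_i=\xi_i^T+D_ie_{n+i}^T\qquad(1\le i\le k),$$
where $\xi_1,\dots,\xi_k$ is a fresh graded sequence in $\mathbb Z^N$. It is square and need not be symmetric. The large diagonal entries give very small weight to walks through the new nodes.

**Lemma 4.** *The matrix $M$ is nonsingular, $\det M$ has the sign of $\det J$, and $\log|\det M|=\tilde O(n)$. The leading $n\times n$ block of $M^{-1}$ is within $2^{-b}$ of $K$ in norm. With high probability, after $\tilde O(n^2)$ preprocessing, we can find $M^{-1}v$ and $M^{-T}v$ within $2^{-\tau}$ in $\tilde O(T\tau)$ bit operations, for $v\in\{0,1\}^N$ and $1\le\tau\le\tilde O(n)$.*

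*Proof.* Let $D=\operatorname{diag}(I_n,D_1,\dots,D_k)$. Then
$$W=MD^{-1}=W_0+E,\qquad W_0=\begin{pmatrix}J&0\\ V&I\end{pmatrix},$$
where $V$ has entries in $\{0,1\}$ and $E$ has entries in $[0,2^{-b}/\Theta]$. We have $\|W_0^{-1}\|\le\nu$ and $\|E\|\le2^{-b}/(16\nu^2)$. Thus $W_0+tE$ is nonsingular for $0\le t\le1$, which gives the sign. The bound $|\det M|\le\|W\|^N\prod_iD_i$ gives the size.

Moreover $\|W^{-1}-W_0^{-1}\|\le2\nu^2\|E\|\le2^{-b}$. The leading block of $W_0^{-1}$ is $K$, and $M^{-1}=D^{-1}W^{-1}$ has the same leading block as $W^{-1}$.

Block substitution and Lemma 1 solve systems in $W_0$ and $W_0^T$ with relative residual $1/32$ at cost $\tilde O(T)$. By the bound on $E$, these routines are solvers for $W$ and $W^T$. Precompute $\tilde O(n)$ bits of $2^{-b}/\Theta$ and of each $1/D_i$, and apply Lemma 1 again. ⋄

Let $C\le\operatorname{coker}M$ be generated by $e_{n+1},\dots,e_{n+k}$. Deleting the last $k$ coordinates shows that
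$$(\operatorname{coker}M)/C\cong A(a).\tag{4}$$
The group $C$ may be very large, but it needs few generators.

**Lemma 5.** *With high probability, $C$ is generated by $\lambda$ elements. For each fixed prime $p$, we have $\Pr[p\nmid|C|]\ge1/4$.*

*Proof.* Let $\Lambda=\{x\in\mathbb Z^N:Yx=0\}$, a direct summand of $\mathbb Z^N$ of rank $k$. The group $C$ is the cokernel of the map $\Lambda\to\mathbb Z^k$ given by $x\mapsto(y_ix)_i$. Its $p$-rank is $k$ minus the rank of the $y_i$ as functionals on $\Lambda/p\Lambda$.

Expose $y_k,\dots,y_1$ in that order. Suppose $y_{i+1},\dots,y_k$ are independent on $\Lambda/p\Lambda$, and say that $y_i$ *fails at $p$* if it lies in their span. Restriction maps $\mathbb Z^N$ onto the dual of $\Lambda/p\Lambda$, so by (3) failure has probability at most $(1-\pi_i)^i$. Hence
$$\Pr[p\nmid|C|]\ge\prod_{i\ge1}(1-2^{-i})-ke^{-\lambda}\ge1/4.$$

The first claim requires a bound for all primes at once. Let $i>\lambda$, and suppose that $y_{i+1},\dots,y_k$ are independent at every prime. Their common kernel in $\Lambda$ has rank $i$. By Cramer's rule it contains vectors $z_1,\dots,z_i$ with entries of $n^{O(1)}$ bits that form $\delta I_i$ on some set $L$ of $i$ coordinates, where $\delta\ne0$. Only $n^{O(1)}$ primes divide $\delta$, and $y_i$ fails at each with probability at most $2^{-\lambda}$.

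For the other primes, condition on the coordinates of $\xi_i$ outside $L$. The integers $y_iz_1,\dots,y_iz_i$ are now independent, and each takes two values that differ by $\delta$. Failure at $p$ forces $p$ to divide all of them. They all vanish with probability at most $2^{-\lambda}$. Otherwise $p$ divides one of at most $2i$ fixed nonzero integers, which leaves $n^{O(1)}$ candidate primes. A candidate that does not divide $\delta$ divides all $i$ numbers with probability at most $(1-\pi_i)^i\le2^{-\lambda}$.

By induction, with high probability $y_{\lambda+1},\dots,y_k$ are independent at every prime. Every $p$-rank of $C$ is then at most $\lambda$. ⋄

### 3.2 Extracting the Large Denominators

**Lemma 6.** *Let $M$ be a bordered matrix, let $\Gamma$ consist of any set of columns of $M^{-1}$ modulo $1$, and write $s_i=s_i(\Gamma)$. For $1\le\ell\le2n$, we can compute $s_1,\dots,s_\ell$ with high probability in $\tilde O(Tn+n\ell^{\omega-1})$ bit operations. If $\ell=O(\lambda)$, we also obtain integer vectors $\alpha_i,\beta_i$, reduced modulo $s_i$, such that*
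$$s_\ell\Big(\Gamma-\sum_{i\le\ell}\frac{\alpha_i\beta_i^T}{s_i}\Big)\equiv0\pmod1.$$

*Proof.* We use an elimination step over $\mathbb Q/\mathbb Z$. Suppose integer vectors $x,z$ satisfy $x^T\Gamma z=1/s_1$. Define $\alpha=s_1\Gamma z$ and $\beta^T=s_1x^T\Gamma$ as integer vectors modulo $s_1$. The map $v\mapsto v-(s_1x^Tv)\Gamma z$ is a projection of the column group with kernel $\langle\Gamma z\rangle\cong\mathbb Z/s_1$. Therefore $\Gamma-\alpha\beta^T/s_1$ has invariant factors $s_2,s_3,\dots$.

If $x^T\Gamma z'=x'^T\Gamma z=0$, this step leaves $\Gamma z'$ and $x'^T\Gamma$ unchanged. So a family with $x_i^T\Gamma z_j=\delta_{ij}/s_i$ lets us take several steps at once.

*Stages.* There is one stage for each $g=0,1,3,7,\dots$ below $\ell$. It starts from
$$\Gamma_g=\Gamma-\sum_{i\le g}\alpha_i\beta_i^T/s_i,$$
whose invariant factors are $s_{g+1},s_{g+2},\dots$. Let $U_g$ and $V_g$ have as columns independent graded sequences of length $g+1+2\lambda$. Apply Lemma 3(a) to the column group of $\Gamma_g$, and then to the row group of $\Gamma_gU_g$. It follows that $V_g^T\Gamma_gU_g$ has the same first $g+1$ invariant factors as $\Gamma_g$. Diagonalize this small matrix by transformations $P,Q$ modulo its common denominator $s_{g+1}$. The leading columns of $V_gP^T$ and $U_gQ$ supply the next $\min(g+1,\ell-g)$ elimination steps.

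*Cost.* Draw all the random matrices in advance and concatenate them as $U$ and $V$. Each has $\tilde O(\ell)$ columns and $\tilde O(n)$ nonzero entries. The matrix $\Gamma_g$ still depends only on earlier stages. We store only $V^T\alpha_i$ and $U^T\beta_i$ modulo $s_i$.

Let $H'=\tilde O(n)$ bound both $n$ and $\log|\det M|$, and put $\tau=\lceil H'/(g+1)\rceil$. Since $\prod_is_i\le2^{H'}$, we have $s_{g+1}\le2^\tau$. Stage $g$ needs the two matrices $V^T\Gamma_gU_g$ and $V_g^T\Gamma_gU$. Their entries have denominators at most $2^\tau$, so it suffices to find them modulo $1$ within $2^{-2\tau-2}$. We treat the first, as the second is symmetric:
$$V^T\Gamma_gU_g=V^T\Gamma U_g-\sum_{i\le g}\frac{(V^T\alpha_i)(U_g^T\beta_i)^T}{s_i}.$$
By Lemma 4, the first term costs $\tilde O((g+1)T\tau)=\tilde O(Tn)$.

For the sum, write $U_g^T\beta_i\bmod s_i=\sum_d2^{\tau d}x_{id}$, where the entries of $x_{id}$ lie in $[0,2^\tau)$. There are at most $g+H'/\tau\le2g+1$ pairs $(i,d)$. Modulo $1$, the sum equals
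$$\sum_{i,d}\operatorname{frac}\big(2^{\tau d}V^T\alpha_i/s_i\big)\,x_{id}^T.$$
We need these fractional parts to $3\tau+O(\log n)$ bits. They can all be read from the binary expansions of the vectors $V^T\alpha_i/s_i$, at total cost $\tilde O(\ell n)$. The resulting matrix product costs $\tilde O(\ell(g+1)^{\omega-1}\tau)=\tilde O(n\ell^{\omega-1})$. The same bound covers the diagonalization, and the products with $P,Q$ that give the new vectors $V^T\alpha_i$ and $U^T\beta_i$.

If $\ell=O(\lambda)$, we can compute $\Gamma_gU_g$ and $V_g^T\Gamma_g$ in full at cost $\tilde O(Tn)$. This gives $\alpha_i$ and $\beta_i$ themselves. The final remainder has exponent $s_{\ell+1}$, which divides $s_\ell$. ⋄

### 3.3 The Doubling Step

*Proof of Theorem 1.* We maintain estimates $\hat K_{ij}$ of the prescribed entries with error at most $2^{-b}$. Initially $b=\lceil2H/n\rceil+6=O(\log n)$, and $n$ applications of Lemma 1 give the estimates at cost $\tilde O(Tn)$.

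While $b<2H+2$, set $k=\lceil2H/b\rceil\le n$ and form $M=M(a,2b)$ with $a_1=\dots=a_k=1$. This is allowed because $kb=O(H)$. Apply Lemma 6 to all columns of $M^{-1}$ with $\ell=2\lambda+1$. We obtain $\sigma=s_\ell(\operatorname{coker}M)$ and a sum $F$ of $\ell$ explicit outer products such that $\sigma(M^{-1}-F)$ is an integer matrix.

By (2), (4) and Lemma 5, $\sigma$ divides $s_{\lambda+1}(A_k)$. By Lemma 3(b), this equals $s_{k+\lambda+1}(A)$. Hence
$$\sigma\le2^{H/k}\le2^{b/2}.$$
Lemma 4 gives $|(M^{-1})_{ij}-K_{ij}|\le2^{-2b}$, so
$$\big|\sigma(\hat K_{ij}-F_{ij})-\sigma\big((M^{-1})_{ij}-F_{ij}\big)\big|\le2^{b/2}\,2^{1-b}\le\tfrac14.$$
Rounding $\sigma(\hat K_{ij}-F_{ij})$ to the nearest integer therefore determines $(M^{-1})_{ij}$ exactly. We take this fraction as the new estimate and replace $b$ by $2b$.

Each step costs $\tilde O(Tn)$, plus $\tilde O(n)$ per prescribed entry. After $O(\log n)$ steps we have $b\ge2H+2$. The denominators of $K$ are at most $2^H$, so continued fractions finish the computation. ⋄

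Together with Lemma 2, and one exact solve for the means, this gives:

**Corollary 1.** *Let $J$ be walk-summable with polynomial margin, and let $h$ have integer entries of polynomial size. All means, variances and edge covariances can be computed exactly, with high probability, in $\tilde O(mn)$ bit operations. The same bound holds for the effective resistances of all edges of a connected graph with positive integer weights of polynomial size.*

For $m=\tilde O(n)$ this is optimal up to logarithmic factors. The chain with $J_{ii}=3$ and $J_{i,i\pm1}=-1$ has
$$K_{ii}=f_{2i}\,f_{2(n+1-i)}/f_{2n+2},$$
where $f_j$ are the Fibonacci numbers. When $n+1$ is prime these fractions are in lowest terms, since $\gcd(f_i,f_j)=f_{\gcd(i,j)}$. Writing them down takes $\Omega(n^2)$ bits.

Theorem 1 uses walk-summability only through the solver. It also gives $\tilde O(mn)$ for positive definite models of polylogarithmic condition number, where Richardson iteration has $T=\tilde O(m)$.

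## 4 Exact Determinant

The common denominator of $K$ is only $s_1(A)$, whereas $|\det J|=\prod_is_i(A)$. We must now recover multiplicities, and we must do so without factoring large integers.

**Theorem 2.** *Let $\ell=\min(n,\lfloor T^{1/(\omega-1)}\rfloor)$. With high probability, $\det J$ can be computed exactly in*
$$\tilde O\big(Tn\,(n/\ell)^{1/3}\big)$$
*bit operations, and the Smith form of $J$ in $\tilde O(Tn\,(n/\ell)^{1/2})$.*

The algorithm reaches $J$ through the following operation, which we call a *probe*. For a finite abelian group $B$, write $\Pi(B)=\prod_{i>\lambda}s_i(B)$.

**Lemma 7.** *Let $a$ be as in Section 3.1, and let $q$ be an independent random $\lambda$-bit prime. With high probability, in $\tilde O(Tn)$ bit operations we can compute $s_i(A(a))$ for all $i\le\lambda+\ell$, and $\operatorname{sign}(\det J)\,\Pi(A(a))$ modulo $q$.*

*Proof.* Draw $\lambda+1$ independent matrices $M(a,0)$. For each, compute the first $\lambda+\ell$ invariant factors of its cokernel by Lemma 6. The choice of $\ell$ makes the cost $\tilde O(Tn)$.

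By (2) and (4), each $i$th factor is a multiple of $s_i(A(a))$, and the two have the same $p$-part if $p\nmid|C|$. Only $n^{O(1)}$ primes divide the determinant of the first matrix. By Lemma 5, each of them divides $|C|$ for all the other matrices with probability at most $(3/4)^\lambda$. So the gcd of the $i$th factors is $s_i(A(a))$.

For one of the matrices, apply Lemma 6 to the last $k$ columns of $M^{-1}$. These generate $C$, so by Lemma 5 the product of their first $\lambda$ invariant factors is $|C|$. Wiedemann's algorithm [8] finds $\det M\bmod q$ in $\tilde O(mn)$ bit operations, since $M$ has $\tilde O(m)$ nonzero entries. Finally,
$$\det M=\operatorname{sign}(\det J)\,|C|\,\Pi(A(a))\prod_{i\le\lambda}s_i(A(a)),$$
and with high probability $q\nmid\det M$. ⋄

Write $d_j=s_{j+\lambda+1}(A)$ for $j\ge0$. By Lemma 3(b),
$$s_{\lambda+1+i}(A_k)=d_{k+i}\quad(i\ge0),\qquad \Pi(A_k)=\prod_{j\ge k}d_j.\tag{5}$$
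One probe thus gives $\ell$ consecutive terms of the sequence $d_j$. Later terms are short, and for them we can do better.

**Lemma 8.** *Let $k\le n$ be a power of two and let $b=H/k$. With high probability, $\prod_{k\le j<2k}d_j$ can be found at the cost of $\tilde O(\sqrt b)$ probes, and the individual terms at the cost of $\tilde O(b)$ probes.*

*Proof.* One probe gives $\sigma=d_k\le2^b$, and we may assume $\sigma>1$. We maintain pairwise coprime integers $c>1$, called *classes*, such that $\sigma$ is a product of positive powers of them. Initially $\sigma$ is the only class. The *$c$-part* of an integer is its largest divisor made of primes dividing $c$. Let $\sigma_c$ be the $c$-part of $\sigma$.

*Simultaneous probes.* Choose an index $k_c\in[k,2k]$ for each class, and set
$$a_i=\prod_{c\,:\,k_c<i}\sigma_c\qquad(1\le i\le2k).$$
Then $\sum_i\log a_i\le kb=H$, so this is a valid probe.

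Let $p\mid c$, and let $e=v_p(\sigma)$ be the exponent of $p$ in $\sigma$. The number $a_i$ is prime to $p$ for $i\le k_c$ and divisible by $p^e$ for $i>k_c$. On $p$-primary parts we therefore have surjections
$$A_{k_c}\to A(a)\to A_{k_c}/p^eA_{k_c}.$$
By (5), $v_p(s_i(A_{k_c}))\le e$ for $i>\lambda$. For these $i$, the invariant factors of all three groups thus have the same $p$-part. Primes not dividing $\sigma$ contribute nothing at these indices, because $A(a)$ is a quotient of $A_k$.

Consequently, for every class at once, $s_{\lambda+1}(A(a))$ has the $c$-part of $d_{k_c}$, and $\Pi(A(a))$ has the $c$-part of $\prod_{j\ge k_c}d_j$. Neither number has any other prime factors.

*Refinement.* Whenever an observed $c$-part $v$ is not a power of $c$, we replace $c$ by a coprime base of $\{c,v\}$. This is a set of pairwise coprime divisors of $c$ whose powers generate both numbers, and it can be found in quadratic time [26]. The new classes inherit the earlier observations. Every observed $c$-part is thus a power of $c$. This arithmetic costs $\tilde O(n^2)$ per probe.

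*Phase 1.* Observe the indices $k$ and $2k$. For a class $c$, call the interval between consecutive observed indices $j<j'$ *open* if $j'-j\ge2$ and the $c$-parts of $d_j$ and $d_{j'}$ differ. In each round, every class with an open interval observes the midpoint of one such interval. A round takes a single probe. Since $d_{j+1}\mid d_j$, a class with no open interval knows its part of every term.

An open interval is dyadic, and it satisfies $v_p(d_j)>v_p(d_{j'})$ for every $p\mid c$. For a fixed $p$, there are at most $v_p(\sigma)$ such intervals of each of the $\log k$ possible lengths. The class containing $p$ bisects each at most once. All classes therefore finish within $b\log k$ rounds, which proves the second claim.

For the first claim, stop after $\lceil\sqrt b\rceil\log k$ rounds. Every prime in an unfinished class then has $v_p(\sigma)>\sqrt b$. Since $\sigma\le2^b$, there are at most $\sqrt b$ such primes.

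*Phase 2.* Treat the unfinished classes one at a time. Let $X[j,j')$ be the $c$-part of $d_j\cdots d_{j'-1}$. Make two probes with the same fresh prime $q$, one with $k_c=j$ and one with $k_c=j'$, keeping all other classes at $k$. The ratio of the results is $X[j,j')\bmod q$. Compare it with $c^e\bmod q$ for $0\le e\le H$. These integers have $n^{O(1)}$ bits, so with high probability congruence implies equality. We can thus test whether $X[j,j')$ is a power of $c$, and find the exponent if it is.

If $X[k,2k)$ passes the test, the class is finished. Otherwise one half of the interval also fails. After $O(\log n)$ tests we reach an index $j$ at which the $c$-part of $d_j$ is not a power of $c$. We observe that index, refine $c$, and continue with the resulting classes.

A refinement either splits a class or replaces it by a proper integer root. There are at most $\sqrt b$ splits, since at most $\sqrt b$ primes remain. Between splits, a class is replaced by a root at most $\log b$ times. Phase 2 therefore uses $\tilde O(\sqrt b)$ probes. ⋄

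*Proof of Theorem 2.* Let $k_0\le n$ be a power of two. By (5), probing $A_0,A_\ell,A_{2\ell},\dots$ gives $s_1(A),\dots,s_\lambda(A)$ and $d_0,\dots,d_{k_0-1}$ in $O(1+k_0/\ell)$ probes. Apply Lemma 8 for $k=k_0,2k_0,\dots$ up to $n$. Since $d_j=1$ for $j\ge n$, we obtain $|\det J|$ at the cost of
$$\tilde O\big(k_0/\ell+\sqrt{n/k_0}\big)$$
probes. Choose $k_0$ within a factor of two of $\ell^{2/3}n^{1/3}$. The sign follows from $\det J\bmod q$.

For the Smith form, the second part of Lemma 8 gives $\tilde O(k_0/\ell+n/k_0)$ probes. Here we choose $k_0$ near $\sqrt{n\ell}$. ⋄

With Lemma 2 and the matrix-tree theorem, we obtain:

**Corollary 2.** *If $J$ is walk-summable with polynomial margin and $m=\tilde O(n)$, then $\det J$ can be computed exactly, with high probability, in*
$$\tilde O\big(n^{\,2+\frac{\omega-2}{3(\omega-1)}}\big)$$
*bit operations. This is $O(n^{2.067})$ by [13, 14], and $\tilde O(n^{13/6})$ for $\omega=3$. The same bounds hold for counting the spanning trees of a graph with $\tilde O(n)$ edges.*

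The gain does not depend on the current value of $\omega$. For $T=\tilde O(m)$ and $\ell<n$, the determinant bound of Theorem 2 equals $\tilde O(n^\omega(\ell/n)^{\omega-4/3})$. This is polynomially below $n^\omega$ whenever $m\le n^{\omega-1-\varepsilon}$ for a fixed $\varepsilon>0$.

## 5 Conclusion and Future Work

In sparse walk-summable models with polynomial margin, loops increase the worst-case bit complexity of exact marginals by at most logarithmic factors. The determinant, and hence the full orbit product of [1], can also be evaluated exactly below the cost of dense linear algebra. The algorithms are centralized and randomized. Their advantage lies in exact and high-precision computation, and we claim none at machine precision.

We have not reached $\tilde O(mn)$ for the determinant. The remaining factor, about $n^{1/15}$ on sparse graphs, comes from separating primes whose multiplicities in the invariant factors nearly agree. Removing it would make the whole determinant as cheap as one residue computed by Wiedemann's method. It also remains open whether Corollary 1 extends to all sparse positive definite models of polynomial condition number.

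## References

[1] J. Johnson, V. Chernyak and M. Chertkov. Orbit-product representation and correction of Gaussian belief propagation. *ICML*, 2009.

[2] D. Malioutov, J. Johnson and A. Willsky. Walk-sums and belief propagation in Gaussian graphical models. *J. Machine Learning Research* 7, 2006.

[3] Y. Weiss and W. Freeman. Correctness of belief propagation in Gaussian graphical models of arbitrary topology. *Neural Computation* 13, 2001.

[4] Y. Liu, V. Chandrasekaran, A. Anandkumar and A. Willsky. Feedback message passing for inference in Gaussian graphical models. *IEEE Trans. Signal Processing* 60, 2012.

[5] D. Spielman and N. Srivastava. Graph sparsification by effective resistances. *SIAM J. Computing* 40, 2011.

[6] D. Durfee, J. Peebles, R. Peng and A. Rao. Determinant-preserving sparsification of SDDM matrices with applications to counting and sampling spanning trees. *FOCS*, 2017.

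[7] R.-H. Li and Y. Yang. An $m+n^{3/2}$ algorithm for counting spanning trees by $\ell_1$-regularized resistance. arXiv:2609.03574, 2026.

[8] D. Wiedemann. Solving sparse linear equations over finite fields. *IEEE Trans. Information Theory* 32, 1986.

[9] A. Storjohann. The shifted number system for fast linear algebra on integer matrices. *J. Complexity* 21, 2005.

[10] A. Storjohann. On the complexity of inverting integer and polynomial matrices. *Computational Complexity* 24, 2015.

[11] S. Birmpilis, G. Labahn and A. Storjohann. A Las Vegas algorithm for computing the Smith form of a nonsingular integer matrix. *ISSAC*, 2020.

[12] S. Birmpilis, G. Labahn and A. Storjohann. A fast algorithm for computing the Smith normal form with multipliers for a nonsingular integer matrix. *J. Symbolic Computation* 116, 2023.

[13] OpenAI. An upper bound of 9/4 for the matrix multiplication exponent. Preprint, github.com/openai/math, 2026.

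[14] R. Pass. Matrix multiplication from polynomial packings: a constructive and elementary proof of $\omega\le9/4$. arXiv:2610.28627, 2026.

[15] J. Kelner. Solving linear systems in $\tilde O(mn\log\frac{\kappa}{\epsilon})$ bit operations. arXiv:2609.38101, 2026.

[16] M. Giesbrecht. Computing Smith forms modulo $p^2$ of sparse matrices faster than matrix multiplication. arXiv:2607.05800, 2026.

[17] Z. Wan. An algorithm to solve integer linear systems exactly using numerical methods. *J. Symbolic Computation* 41, 2006.

[18] W. Eberly, M. Giesbrecht and G. Villard. On computing the determinant and Smith form of an integer matrix. *FOCS*, 2000.

[19] G. Villard. Computing the Frobenius normal form of a sparse matrix. *CASC*, 2000.

[20] J. von zur Gathen and J. Gerhard. *Modern Computer Algebra*, 3rd ed. Cambridge University Press, 2013.

[21] D. Spielman and S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. *SIAM J. Matrix Analysis and Applications* 35, 2014.

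[22] J. Kelner, L. Orecchia, A. Sidford and Z. A. Zhu. A simple, combinatorial algorithm for solving SDD systems in nearly-linear time. *STOC*, 2013.

[23] A. Ahmadinejad, A. Jambulapati, A. Saberi and A. Sidford. Perron–Frobenius theory in nearly linear time. *SODA*, 2019.

[24] A. Storjohann. *Algorithms for Matrix Canonical Forms*. PhD thesis, ETH Zürich, 2000.

[25] A. Odlyzko. On subspaces spanned by random selections of $\pm1$ vectors. *J. Combinatorial Theory A* 47, 1988.

[26] E. Bach, J. Driscoll and J. Shallit. Factor refinement. *J. Algorithms* 15, 1993.
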